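# Random regular graphs of every degree from 3 to n − 4 are nonsingular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjacency matrix of a uniformly random simple $d$-regular graph on $n$ vertices is singular with probability $O(n^{-c})$, uniformly for $3\le d\le n-4$. This range is best possible, and the result settles Vu's conjecture for all degrees. We also determine the limiting law of each odd Sylow subgroup of the sandpile group, uniformly for $3\le d\le n/2$.

## 1. Introduction

Let $G_{n,d}$ be a uniformly random simple $d$-regular graph on $[n]$, where $nd$ is even, and let $A$ be its adjacency matrix. Vu conjectured that $A$ is nonsingular with probability $1-o(1)$ for every $3\le d\le n-1$; see [19], [20, §5] and [7].

### Previous results

- For fixed $d$, the conjecture was proved by Huang [10], with a polynomial bound. For even $n$ it was also proved by Mészáros [14] and by Nguyen and Wood [15].
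- Bulk universality at a fixed energy excludes an eigenvalue at a prescribed point. Landon, Sosoe and Yau [11] obtained it for $n^{\varepsilon}\le d\le n^{2/3-\varepsilon}$. (The survey [20] quotes this without the upper limit; see [3, §2.4] for the range.) Bourgade and Huang [3] extended bulk universality down to $d\gg(\log n)^{24}$. It is now also known for fixed $d$ [9, 16].
- For $\varepsilon n\le d\le(1-\varepsilon)n$, Song, Wang, Yin and Yu [17] proved an exponential bound.

To my knowledge, the conjecture remained open for slowly growing degrees such as $d\approx\log n$, for almost linear degrees such as $d\approx n/\log n$, and for the complementary degrees.

### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that, for all $3\le d\le n-4$ with $nd$ even and every integer $\lambda\ne d$,
$$\mathbb P\big(\det(A-\lambda I)=0\big)\le Cn^{-c}.$$

This decides the conjecture for every degree. For $d=n-1$ the matrix is nonsingular. For $d=n-2$ and $d=n-3$ the conjecture as stated is false, because the complement has eigenvalue $-1$. Indeed, the complement is either a perfect matching or a random 2-regular graph, and the latter has a cycle of length divisible by 3 with probability $1-o(1)$.

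The proof gives $c=10^{-6}$. The bounds of [10] and [17] are stronger in their own ranges.

The *sandpile group* of a $d$-regular graph is the cokernel of the matrix obtained from $dI-A$ by deleting the last row and column. For a finite abelian $p$-group $P$, put
$$w_p(P)=\frac{\#\{\text{symmetric bilinear perfect pairings }P\times P\to\mathbb C^*\}}{|P|\,|\mathrm{Aut}\,P|}\prod_{k\ge1}(1-p^{1-2k}).$$

**Theorem 2.** Fix an odd prime $p$ and a finite abelian $p$-group $P$. Let $\mathcal S$ be the sandpile group of $G_{n,d}$. Uniformly for $3\le d\le n/2$,
$$\mathbb P(\mathcal S\otimes\mathbb Z_p\cong P)\to w_p(P),$$
where $\mathbb Z_p$ denotes the $p$-adic integers. The same holds for $\operatorname{coker}(A-\lambda I)$, uniformly over integers $\lambda$ with $p\nmid d-\lambda$.

Wood [21] proved this law for dense Erdős–Rényi graphs. Mészáros [14] proved it for the union of a fixed number of random perfect matchings. For the uniform model, Theorem 2 appears to be new even when $d=3$.

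### Method

We start from the idea of Aigner-Horev and Person [1], which builds on Ferber [6]. They reduce modulo a growing prime and treat almost constant vectors separately. For every other vector $v$, they use independent swaps and Fourier analysis to show that the image of $v$ is nearly uniform. A first moment finishes their proof.

That last step needs probability estimates that are accurate up to a constant factor. Our estimates for regular graphs lose a factor $e^{o(n)}$. They still show that every vector with a sparse image is equidistributed, apart from local exceptions. This applies both to kernel vectors and to columns of the inverse.

We deduce that one random switching acts on the cokernel like adding two uniformly random rows and columns. Switching essentially preserves the law of the graph, so the cokernel must follow the stationary law of that operation.

Switchings were used to raise the rank of regular digraphs in [12]. He and Huang [8] combine them with finite-field information on the inverse, for digraphs of fixed degree. Our use of Cauchy–Schwarz is a form of the decoupling in [5]. The entropy count in Section 4 is a quantitative star–edge inequality [2], and is related to the counts in [10, 14].

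### Quoted results

Besides textbook facts, we use three results.

- **(F1)** [18] For each $\alpha\in(0,1)$ there is $C_\alpha$ such that the following holds for $n^\alpha\le d\le n/2$. With probability at least $1-1/n$, all eigenvalues of $A$ other than the largest have absolute value at most $C_\alpha\sqrt d$.
- **(F2)** [13] For $d=o(\sqrt n)$, the configuration model is simple with probability $\exp\big(-\frac{d^2-1}4-\frac{d^3}{12n}+O(d^2/n)\big)$.
- **(F3)** [4, 21] The cokernel of a Haar-random symmetric $k\times k$ matrix over $\mathbb Z_p$ is isomorphic to $P$ with probability tending to $w_p(P)$ as $k\to\infty$.

## 2. Set-up

Unless stated otherwise, $3\le d\le n/2$ and $n$ is large. Let $\lambda$ be any integer, possibly depending on $n$ and $d$, and put $B=A-\lambda I$. Fix an integer $K\ge1$. Implied constants depend only on $K$.

Put $Q=n^{1/10000}$. Throughout, $q$ is a power of an odd prime $p$ with $1<q\le Q$, and $e_q(t)=\exp(2\pi\mathrm i t/q)$. Call $d$ *small* if $d\le Q^{100}=n^{0.01}$, and *large* otherwise. Set
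$$\eta=n^{-0.23}\ \text{ for small }d,\qquad \eta=Q^{-3}\ \text{ for large }d.$$

For a vertex set $J$, let $N[J]$ be its closed neighbourhood, and let $h_J$ be the indicator of $[n]\setminus N[J]$. We write $\mathbb E_{ij}$ for the average over the $nd$ oriented edges $(i,j)$. The eigenvalues of $A$ are $d=\lambda_1\ge\dots\ge\lambda_n$, and $\sigma=\max_{k\ge2}|\lambda_k|$.

### Switchings

A *switching* of $G$ is a quadruple $(a,b,i,j)$ such that $ab$ and $ij$ are edges, $i\notin N[a]$ and $j\notin N[b]$. The four vertices are then distinct. Performing the switching replaces $ab,ij$ by $ai,bj$, and we say that it *uses* these four pairs.

The result $G'$ is a simple $d$-regular graph, and the switching $(a,i,b,j)$ of $G'$ restores $G$. The matrix changes by
$$B'=B+xy^T+yx^T,\qquad x=\mathbf e_a-\mathbf e_j,\quad y=\mathbf e_i-\mathbf e_b.\tag{1}$$

If $\bar A$ is the adjacency matrix of the complement, the number of switchings is
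$$\Lambda(G)=\operatorname{tr}(A\bar AA\bar A)=d^2(n-1-d)^2+\sum_{k\ge2}\lambda_k^2(1+\lambda_k)^2.$$
Put $\Lambda_0=d^2(n-1-d)^2$. Since $\sum_k\lambda_k^2=nd$,
$$(nd)^2/5\le\Lambda_0\le\Lambda(G)\le\min\{(nd)^2,\ \Lambda_0+(1+\sigma)^2nd\}.\tag{2}$$
A given pair is used by at most $8nd$ switchings. A given vertex occurs in at most $4nd^2$ switchings.

### Vectors with sparse image

Call $v\in(\mathbb Z/q)^n$ *almost null* if $Bv$ has at most $K$ nonzero entries. Call it *spread* if $v\bmod p$ differs from every constant vector in at least $\eta n$ coordinates.

**Proposition 3.** With probability $1-O(n^{-1/10})$, the following hold for all $p$ and $q$ as above.

**(A)** If $v,w\in(\mathbb Z/q)^n$ are almost null, at least one of them is spread, and $|J|,|J'|\le2$, then
$$\big|\mathbb E_{ij}\,h_J(i)h_{J'}(j)\,e_q(v_i+w_j)\big|\le2/Q.$$

**(B)** If $v\in\mathbb F_p^n$ is almost null, nonconstant and not spread, then $d\le5K$ and $Bv\ne0$. Moreover, every vertex of $\operatorname{supp}(Bv)$ is within distance $5K$ of two distinct nonadjacent vertices of $\operatorname{supp}(Bv)$.

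Call a graph with these properties *$K$-good*. We prove the proposition in the next two sections. By symmetry, we may assume in (A) that $v$ is spread.

## 3. Proof of Proposition 3 for large degrees

Call $G$ an *expander* if $\sigma\le C_{0.01}\sqrt d$. By (F1), this fails with probability at most $1/n$. In an expander, $\sigma/d=O(Q^{-50})$.

For $f,g\in\mathbb C^n$, the expander mixing lemma states that
$$\Big|f^TAg-\frac dn\sum_if_i\sum_jg_j\Big|\le\sigma\|f\|_2\|g\|_2.\tag{3}$$
Put $\zeta=Q^{-5}$ and $e(S,T)=\mathbf 1_S^TA\mathbf 1_T$. In an expander, (3) gives
$$e(S,T)\ge0.9\,d|S||T|/n\qquad\text{whenever }|S|,|T|\ge\zeta n/4.\tag{4}$$

**Lemma 4.** With probability $1-O(1/n)$, for every odd prime $p\le Q$, every nonconstant almost null vector in $\mathbb F_p^n$ is spread. In particular, (B) holds.

*Proof.* Fix $v,t\in\mathbb F_p^n$ and $\gamma\in\mathbb F_p$ such that $S=\{k:v_k\ne\gamma\}$ has size $s$, with $1\le s<\eta n$. Put $m=s\lceil Q\rceil$.

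Given an expander $G$ with $Bv=t$, choose $m$ switchings $(a_k,b_k,i_k,j_k)$ of $G$ in turn. We require $a_k\in S$ and $b_k,i_k,j_k\notin X$, where $X$ consists of $S$ and all previously chosen vertices.

At every step $|X|\le8sQ=o(n)$. By (3),
$$e(S,X)\le ds|X|/n+\sigma s\sqrt{8Q}=o(ds).$$
So there are at least $ds/2$ choices for $(a_k,b_k)$. The complements of $N[a_k]\cup X$ and $N[b_k]\cup X$ each have size at least $n/3$. By (4), there are at least $nd/10$ choices for $(i_k,j_k)$.

These switchings use disjoint sets of pairs, so we can perform them all and obtain a graph $G'$. By (1),
$$B'v-t=\sum_{k=1}^m(v_{a_k}-\gamma)(\mathbf e_{i_k}-\mathbf e_{b_k}).$$
Thus $G'$ determines the set of the $2m$ vertices $b_k,i_k$. In $G'$, the vertex $a_k$ is adjacent to $i_k$, and $j_k$ is adjacent to $b_k$. Hence each $G'$ arises in at most $(2m)!\,d^{2m}$ ways. Double counting gives
$$\mathbb P(\text{expander},\ Bv=t)\le\Big(\frac{4m^2d^2}{snd^2/20}\Big)^m\le(320/Q)^{sQ}.$$
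For each $s$ there are at most $p(np)^{s+K}$ pairs $(v,t)$ with $|\operatorname{supp}t|\le K$. The sum over $s$ and $p$ is $O(e^{-Q})$. ∎

The next lemma is our counterpart of the main Fourier estimate in [1].

**Lemma 5.** Let $v,t\in(\mathbb Z/q)^n$ with $v$ spread. Let $J,W\subseteq[n]$ with $|J|\le2$. Then
$$\mathbb P(\text{expander},\ Bv=t,\ N[J]=W)\le q^{-n}e^{O(\eta n\log n)}\,\mathbb P(N[J]=W).$$

*Proof.* Put $m=\lceil nQ^{23}\rceil$, so that $m/(nd)=O(Q^{-77})$.

*Step 1: switchings in prescribed sets.* Let $G$ be an expander, and let $S_1,\dots,S_4$ be sets of size at least $\zeta n$, not necessarily disjoint.

By (3) and $d\le n/2$, at most $36\sigma^2/|S_3|=O(1/\zeta)$ vertices $a$ have more than $2|S_3|/3$ neighbours in $S_3$. Delete these vertices from $S_1$. Likewise, delete from $S_2$ the vertices with more than $2|S_4|/3$ neighbours in $S_4$.

Apply (4) to the remaining parts of $S_1$ and $S_2$ to choose $(a,b)$. Then apply it to $S_3\setminus N[a]$ and $S_4\setminus N[b]$ to choose $(i,j)$. This gives at least $\zeta^4(nd)^2/400$ switchings in $S_1\times S_2\times S_3\times S_4$.

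Now let $G'$ be a $d$-regular graph that differs from an expander in at most $4m$ pairs. Their sets of switchings differ in $O(mnd)$ elements. Therefore a uniformly random switching of $G'$ lies in $S_1\times\dots\times S_4$ with probability at least $\zeta^4/500$. By (2), we also have $\Lambda(G')\le\Lambda_0+O(mnd+nd^2)$.

*Step 2: independent switchings.* Fix such a graph $G'$. For a uniformly random switching of $G'$, put
$$\Delta=(xy^T+yx^T)v,\qquad\phi(\xi)=\mathbb E\,e_q(\xi\cdot\Delta).$$
Suppose that $\xi\in(\mathbb Z/q)^n$ differs from every constant vector in at least $\eta n$ coordinates. Give vertex $k$ the colour $z_k=(\xi_k,v_k)$. Then
$$\xi\cdot\Delta=\langle z_a-z_j,\ z_i-z_b\rangle,\qquad\text{where }\langle(\alpha,\beta),(\alpha',\beta')\rangle=\alpha\beta'+\beta\alpha'.$$

Call a colour *popular* if it occurs at least $\zeta n$ times. The other colours cover fewer than $q^2\zeta n\le\eta n$ vertices. So some two popular colours have difference $(\alpha,\beta)$ with $\beta$ a unit. Similarly, some two have difference $(\alpha',\beta')$ with $\alpha'\ne0$.

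If $\alpha\ne0$, then $\langle(\alpha,\beta),(\alpha,\beta)\rangle=2\alpha\beta\ne0$. If $\alpha=0$, then $\langle(\alpha,\beta),(\alpha',\beta')\rangle=\beta\alpha'\ne0$. By Step 1, $\xi\cdot\Delta$ takes some value $\tau\ne0$ with probability at least $\zeta^4/500$. Taking four copies of one popular colour class gives the same bound for the value $0$. Since $2-|1+e_q(\tau)|\ge4/q^2$,
$$|\phi(\xi)|\le1-Q^{-22}/125,\qquad\text{so}\qquad|\phi(\xi)|^m\le e^{-nQ/125}\le q^{-n}.$$

There are at most $q(nq)^{\eta n}$ other vectors $\xi$. For independent copies $\Delta_1,\dots,\Delta_m$ of $\Delta$, Fourier inversion now gives
$$\max_u\mathbb P(\Delta_1+\dots+\Delta_m=u)\le q^{-n}\sum_\xi|\phi(\xi)|^m\le q^{-n}\big(1+q(nq)^{\eta n}\big)=:\rho.\tag{5}$$

*Step 3: double counting.* Take an expander with $Bv=t$ and $N[J]=W$. Choose a sequence of $m$ of its switchings that avoid the vertices of $J$ and use disjoint sets of pairs. There are at least $(\Lambda_0-O(mnd+nd^2))^m$ choices. Performing the switchings gives a graph $G'$ as in Step 1, which still has $N[J]=W$.

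Given $G'$, the sequence of reverse switchings determines both the original graph and the original sequence. Each reverse switching is a switching of $G'$, and their vectors $\Delta$ sum to $t-B'v$. By (5), each $G'$ arises in at most $\Lambda(G')^m\rho$ ways.

The ratio of the two probabilities in the lemma is therefore at most
$$\rho\exp\big(O(m^2/(nd)+m/n)\big)=\rho\exp\big(O(nQ^{-54})\big).$$
This proves the lemma. ∎

*Proof of (A).* Fix $J$ and $W$. By Hoeffding's inequality, at most $4q^ne^{-n/(4Q^2)}$ vectors $v$ satisfy
$$\Big|\sum_{i\notin W}e_q(v_i)\Big|>n/Q.$$
Sum Lemma 5 over the spread vectors among these. Then sum over $W$, and over the $n^{O(1)}$ choices of $q$, $J$ and $t$ with $|\operatorname{supp}t|\le K$. Since $\eta\log n=o(Q^{-2})$, the total is $O(e^{-n/(5Q^2)})$.

So with probability $1-O(1/n)$, the graph is an expander and every spread almost null $v$ satisfies $|\sum_ih_J(i)e_q(v_i)|\le n/Q$ for all $|J|\le2$. By (3), the average in (A) then has modulus at most $1/Q+\sigma/d\le2/Q$. ∎

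## 4. Proof of Proposition 3 for small degrees

### Proof of (A)

We use the configuration model, a uniformly random pairing of $nd$ half-edges. Conditioned on being simple, it gives $G_{n,d}$. By (F2), it is simple with probability at least $e^{-d^2}$.

Let $V=(\mathbb Z/q)^2$. A *decoration* gives each vertex $i$ a colour $z_i\in V$, and gives its half-edges labels $y_{i,1},\dots,y_{i,d}\in V$.

- Its *type* is the law $\nu$ of $(z_i,y_{i,k})$ for a uniformly random half-edge $(i,k)$.
- It is *admissible* if $\sum_ky_{i,k}=\lambda z_i$ for all but at most $2K$ vertices $i$.
- A pairing *realizes* it if each label equals the colour of the vertex at the other end of the edge.

Almost null vectors $v,w$ give a realized admissible decoration with $z_i=(v_i,w_i)$. A realized type is symmetric.

Fix a symmetric type $\nu$ of some admissible decoration. Let $\mu$ be its marginal, put $m_{st}=nd\,\nu(s,t)$, and let $H$ denote Shannon entropy. A decoration of type $\nu$ cannot be realized if some $m_{ss}$ is odd. Otherwise it is realized with probability
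$$\frac{\prod_{s<t}m_{st}!\,\prod_s(m_{ss}-1)!!}{(nd-1)!!}\le\Big(\frac{nd\prod_{s,t}m_{st}!}{(nd)!}\Big)^{1/2}\le(nd+1)^{q^4}e^{-ndH(\nu)/2}.\tag{6}$$
Here $V$ is ordered arbitrarily. The last step is the standard entropy lower bound for a multinomial coefficient.

Choose a uniformly random admissible decoration of type $\nu$, and independently a uniformly random vertex. Let $(X,Y_1,\dots,Y_d)$ be the colour and the labels at that vertex. By subadditivity and concavity of entropy, the number of admissible decorations of type $\nu$ is at most
$$\exp\big(nH(X,Y_1,\dots,Y_d)\big).\tag{7}$$
By symmetry among the half-edges at a vertex, each $(X,Y_k)$ has law $\nu$.

Put
$$I=2H(\mu)-H(\nu),\qquad D=dH(\mu)-H(X,Y_1,\dots,Y_{d-1}).$$
Then $D$ is the relative entropy of the law of $(X,Y_1,\dots,Y_{d-1})$ with respect to $\mu^{\otimes d}$. Subadditivity conditional on $X$ gives $D\ge(d-1)I$.

The variable $T=\sum_{k\le d}Y_k-\lambda X$ is nonzero with probability at most $2K/n$, so $H(T)=O(\log n/n)$. Also, $Y_d$ is determined by $T,X,Y_1,\dots,Y_{d-1}$. Hence
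$$H(X,Y_1,\dots,Y_d)-\frac d2H(\nu)\le-D+\frac d2I+H(T)\le-\frac D4+O\Big(\frac{\log n}n\Big).\tag{8}$$
The last inequality uses $d/(2(d-1))\le3/4$, which holds because $d\ge3$.

There are at most $(nd+1)^{q^4}$ types. By (6)–(8), the probability that $G_{n,d}$ realizes an admissible decoration whose type has $D>n^{-1/2}$ is at most
$$e^{d^2}(nd+1)^{2q^4}n^{O(1)}e^{-\sqrt n/4}=O(e^{-\sqrt n/5}).$$
We exclude this event for all $q\le Q$.

Now take almost null vectors $v,w$ with $v$ spread, and consider their type $\nu$. By Pinsker's inequality, the law of $(X,Y_1,\dots,Y_{d-1})$ is within $\varepsilon=n^{-1/4}$ of $\mu^{\otimes d}$ in total variation.

Put $\varphi=\frac1n\sum_ie_q(v_i)$. Outside an event of probability at most $2K/n$, we have $Y_d=\lambda X-\sum_{k<d}Y_k$. Applying $e_q$ to first coordinates and taking expectations gives
$$|\varphi|\le|\varphi|^{d-1}+2\varepsilon+4K/n\le|\varphi|^2+3\varepsilon.$$
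On the other hand, $v$ is spread, so
$$2(1-|\varphi|)\ge1-|\varphi|^2=\frac1{n^2}\sum_{i,j\in[n]}\Big(1-\cos\frac{2\pi(v_i-v_j)}q\Big)\ge\frac{8\eta}{q^2}.$$
Together these give $|\varphi|\le\varepsilon q^2/\eta\le n^{-0.019}$.

Finally, $\nu$ is within $\varepsilon$ of $\mu\otimes\mu$. The factors $h_J,h_{J'}$ affect only a fraction $O(d/n)$ of the oriented edges. So the average in (A) has modulus at most $|\varphi|+2\varepsilon+O(d/n)\le2/Q$. ∎

### Proof of (B)

We first show that, with probability $1-O(n^{-1/10})$,
$$\text{every vertex set }T\text{ with }|T|\le n^{0.79}\text{ spans at most }1.1|T|\text{ edges.}\tag{9}$$

Let $F$ be a set of at most $n/2$ pairs, and let $ab\in F$. A graph containing $F$ has at least $nd-2d(d+1)-n\ge nd/2$ switchings $(a,b,i,j)$ with $ij\notin F$. Each gives a graph containing $F\setminus\{ab\}$, and each such graph arises in at most $d^2$ ways. By induction, $\mathbb P(F\subseteq G_{n,d})\le(2d/n)^{|F|}$.

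For $t\le n^{0.79}$, put $k=\lfloor t/10\rfloor+1$. The probability that some $t$-set spans at least $t+k$ edges is at most
$$(en/t)^t(etd/n)^{t+k}=(e^2d)^t(etd/n)^k\le(e^{21}n^{-0.1})^k.$$
Summing over $t$ proves (9).

Assume (9), and let $v$ be as in (B). Write $v=\gamma\mathbf 1+u$ with $1\le|\operatorname{supp}u|<n^{0.77}$. Then $|N[\operatorname{supp}u]|\le n^{0.79}$. Evaluating $Bv$ at a vertex outside $N[\operatorname{supp}u]\cup\operatorname{supp}(Bv)$ gives $\gamma(d-\lambda)=0$. Hence $Bv=Bu$.

Join two vertices of $\operatorname{supp}u$ if their distance in $G$ is at most 2, and call the resulting components *clusters*. Let $S$ be a cluster, of size $s$. Let $U$ be the set of vertices outside $S$ with exactly one neighbour in $S$.

A vertex of $U$ lies outside $\operatorname{supp}u$ and has exactly one neighbour in $\operatorname{supp}u$. So $U\subseteq\operatorname{supp}(Bv)$, and in particular $|U|\le K$.

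Let $e(S)$ and $e(U)$ be the numbers of edges inside $S$ and $U$. The set $N[S]$ spans at least $ds-e(S)+e(U)$ edges, and
$$|N[S]|\le s+|U|+\tfrac12\big(ds-2e(S)-|U|\big).$$
Applying (9) to $N[S]$ gives
$$(9d-22)s+20e(U)\le11|U|.\tag{10}$$
It follows that $d\le5K$. It also follows that any two vertices of $N[S]$ are within distance $2s\le5K$.

We claim that $U$ contains two distinct nonadjacent vertices. Otherwise $e(U)=\binom{|U|}2$, and (10) forces $|U|=1$, $d=3$ and $s\le2$. If $s=1$, then $|U|=3$. If $s=2$, then $U$ is the symmetric difference of two sets of equal size, so $|U|$ is even. Both cases are contradictions.

Every vertex of $\operatorname{supp}(Bu)$ lies in $N[S]$ for some cluster $S$, so (B) follows. This completes the proof of Proposition 3. ∎

## 5. The effect of one switching

### A Markov chain

Consider symmetric matrices over $\mathbb Z/q$ of all sizes, including the empty matrix $\varnothing$. Let $\sim$ be the equivalence relation generated by
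$$M\sim U^TMU\quad(U\text{ invertible}),\qquad M\sim M\oplus M_0\quad(M_0\text{ symmetric and invertible}).$$
The cokernel of $M$ depends only on its class $[M]$. So does the corank $r(M)$ of $M\bmod p$. Taking the Schur complement of an invertible principal block preserves the class.

A symmetric matrix over a field has an invertible principal submatrix whose size equals its rank. So each class of corank $r$ contains an $r\times r$ matrix that vanishes modulo $p$. In particular, there are finitely many classes of each corank.

For $M$ of size $k$, let $\Pi([M],\cdot)$ be the law of the class of
$$\begin{pmatrix}M&Y\\Y^T&Z\end{pmatrix}.$$
Here $Y$ is a uniformly random $k\times2$ matrix, and $Z$ is an independent uniformly random symmetric $2\times2$ matrix.

This law depends only on $[M]$. A congruence of $M$ preserves the law of $Y$. Eliminating an invertible direct summand of $M$ only shifts $Z$ by a matrix independent of $Z$.

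The law $\Pi^k([\varnothing],\cdot)$ is that of the class of a uniformly random symmetric $2k\times2k$ matrix. So every class can be reached from $[\varnothing]$. Conversely, $\begin{pmatrix}M&I\\I&0\end{pmatrix}$ is invertible, so $[\varnothing]$ can be reached from every class. In both statements we add a summand $(1)$ if parity requires it. Also $\Pi([\varnothing],[\varnothing])>0$. Thus $\Pi$ is irreducible and aperiodic.

### A switching simulates the chain

We consider two cases.

1. If $p\nmid d-\lambda$, let $M(G)=B\bmod q$.
2. If $\lambda=d$, let $M(G)$ be $B\bmod q$ with row and column $n$ deleted. In this case we extend vectors by a zero in coordinate $n$.

In both cases, an almost null vector in the domain of $M(G)$ that is nonzero modulo $p$ is nonconstant modulo $p$. In case 1 this holds because $B\mathbf 1=(d-\lambda)\mathbf 1$. In case 2 it holds because coordinate $n$ vanishes.

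**Proposition 6.** Fix $r_0\ge2$, and put $K=r_0+5$ and $\delta=q^{2r_0+3}Q^{-1/2}$. Let $G$ be $K$-good, and let $G'$ be obtained from $G$ by a uniformly random switching. Write $M=M(G)$, $M'=M(G')$ and $r=r(M)$.

**(i)** If $r\le r_0$, the law of $[M']$ is within $O(\delta)$ of $\Pi([M],\cdot)$ in total variation.

**(ii)** If $r\ge r_0$, then $\mathbb P(r(M')\ne r-2)\le2p^{1-r_0}+O(\delta)$.

*Proof.* Choose a set $R$ of $r$ indices such that the principal submatrix $M_0$ on the other indices is invertible. Put $R^+=R\cup\{n\}$. Let $\Gamma$ be $M_0^{-1}$, padded with zeros. For $k\in R$, put $u^{(k)}=\mathbf e_k-\Gamma M\mathbf e_k$. Then:

- $Mu^{(k)}$ is supported on $R$ and vanishes modulo $p$;
- $u^{(k)}$ agrees with $\mathbf e_k$ on $R$;
- if $f$ vanishes on $R^+$, then $B\Gamma f-f$ is supported on $R^+$.

In the basis formed by the $\mathbf e_k$ with $k\notin R$ and the $u^{(k)}$, the matrix $M$ becomes $M_0\oplus M_1$. Here $M_1\equiv0\pmod p$.

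Let $X$ be the matrix with columns $x,y$ from (1), with row $n$ deleted in case 2. Let $\Theta=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Two Schur complements give
$$M'=M+X\Theta X^T\sim\begin{pmatrix}M&X\\X^T&-\Theta\end{pmatrix}\sim\begin{pmatrix}M_1&Y\\Y^T&Z\end{pmatrix}.\tag{11}$$
Here $Y$ has rows $(u^{(k)}\cdot x,\ u^{(k)}\cdot y)$, and $Z=-\Theta-X^T\Gamma X$.

Suppose that $r\le r_0$. The pair $(Y,Z)$ lies in a group of order at most $q^{2r_0+3}$. To prove (i), it therefore suffices to show that every nontrivial Fourier coefficient of its law is $O(Q^{-1/2})$.

A character has the form $e_q(\ell)$, where
$$\ell=u\cdot x+u'\cdot y+\alpha Z_{11}+\beta Z_{22}+\gamma Z_{12}$$
and $u,u'$ are linear combinations of the $u^{(k)}$. By (2), the Fourier coefficient has modulus at most $5|\Phi|$, where
$$\Phi=\mathbb E_{ab}\,\mathbb E_{ij}\,h_{\{a\}}(i)\,h_{\{b\}}(j)\,e_q(\ell).$$

*Characters with $\alpha=\beta=\gamma=0$.* Divide $q$ and the coefficients of $u,u'$ by the largest power of $p$ that divides all these coefficients. We may then assume that one of $u,u'$ is nonzero modulo $p$.

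That vector is nonconstant modulo $p$, and its image under $B$ modulo $p$ is supported on $\{n\}$. By (B), it is spread. Both $u$ and $u'$ are almost null, and $\ell=u_a-u'_b+u'_i-u_j$. Applying (A) for each fixed $(a,b)$ gives $|\Phi|\le2/Q$.

*Characters with $(\alpha,\beta,\gamma)\ne0$.* Expanding $Z$ gives
$$\ell=f(a,b)+g(i,j)+2\alpha\Gamma_{aj}+2\beta\Gamma_{bi}-\gamma(\Gamma_{ai}+\Gamma_{bj})$$
for some functions $f$ and $g$. Cauchy–Schwarz in $(i,j)$, followed by the triangle inequality, removes $f$ and $g$:
$$|\Phi|^2\le\mathbb E_{ab}\,\mathbb E_{a'b'}\Big|\mathbb E_{ij}\,h_{\{a,a'\}}(i)\,h_{\{b,b'\}}(j)\,e_q(v_i+w_j)\Big|,\tag{12}$$
where
$$v=\Gamma\big(2\beta(\mathbf e_b-\mathbf e_{b'})-\gamma(\mathbf e_a-\mathbf e_{a'})\big),\qquad w=\Gamma\big(2\alpha(\mathbf e_a-\mathbf e_{a'})-\gamma(\mathbf e_b-\mathbf e_{b'})\big).$$
After dividing $q,\alpha,\beta,\gamma$ in (12) by a common power of $p$, we may assume that one of $\alpha,\beta,\gamma$ is a unit.

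Discard the pairs of edges for which $a,b,a',b'$ are not distinct or meet $R^+$. If $d\le5K$, also discard those for which $\{a,b\}$ is within distance $5K$ of $\{a',b'\}\cup R^+$. Only a fraction $O(1/n)$ of the pairs is discarded.

For a remaining pair, $Bv$ and $Bw$ are supported on $\{a,b,a',b'\}\cup R^+$. So $v$ and $w$ are almost null. Since $p$ is odd, one of $Bv,Bw$, say $Bv$, is nonzero modulo $p$ at $a$ or at $b$. In particular, $v$ is nonconstant modulo $p$.

Suppose that $v$ is not spread. Then (B) gives $d\le5K$, and gives two distinct nonadjacent vertices of $\operatorname{supp}(Bv)$ within distance $5K$ of $\{a,b\}$. The only candidates are $a$ and $b$, which are adjacent. So $v$ is spread.

By (A), the inner average in (12) has modulus at most $2/Q$. Hence $|\Phi|^2=O(1/Q)$, which proves (i).

For (ii), work modulo $p$ and choose any $r_0$ of the vectors $u^{(k)}$. They lie in the kernel of $M\bmod p$, so the argument for $\alpha=\beta=\gamma=0$ applies to them however large $r$ is. The corresponding $r_0$ rows of $Y\bmod p$ are therefore within $O(\delta)$ of uniform.

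A uniformly random $r_0\times2$ matrix over $\mathbb F_p$ has rank less than 2 with probability at most $(p+1)p^{-r_0}\le2p^{1-r_0}$. If $Y$ has rank 2 modulo $p$, then the last matrix in (11) has corank $r-2$. ∎

## 6. Proofs of the theorems

Choose uniformly at random a pair consisting of a $d$-regular graph $G$ and one of its switchings. Let $G'$ be the result of the switching. Reversing the switching is an involution on such pairs, so $(G,G')$ and $(G',G)$ have the same law. Conditional on $G$, the switching is uniform.

The law of $G$ is the uniform law weighted by $\Lambda(G)/\Lambda_0$. By (2), this weight always lies in $[1,5]$. It equals $1+O(n^{-1/2})$ for every graph when $d$ is small, and for every expander when $d$ is large. So the law of $G$ is within $O(n^{-1/2})$ of that of $G_{n,d}$ in total variation.

Write $r=r(M(G))$ and $r'=r(M(G'))$.

### Proof of Theorem 1

We may assume that $|\lambda|\le n$, since otherwise $\lambda$ is not an eigenvalue. First let $d\le n/2$, and for now allow $\lambda=d$.

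Put $c=10^{-6}$. Choose an odd prime $p\in[n^c,2n^c]$, with $p\nmid d-\lambda$ if $\lambda\ne d$. This is possible for large $n$: the number of primes in the interval tends to infinity, and only $O(1)$ of them divide a given nonzero integer of absolute value at most $2n$.

Apply Proposition 6 with $q=p$ and $r_0=2$. Then $\delta=p^7Q^{-1/2}=O(1/p)$.

For $r\le2$, the determinant of $\begin{pmatrix}0_r&Y\\Y^T&Z\end{pmatrix}$ is a nonzero polynomial of degree at most 4 in the entries of $Y$ and $Z$. By the Schwartz–Zippel lemma, it vanishes for uniformly random $Y,Z$ with probability at most $4/p$.

Use Proposition 6(i) when $r\le2$ and Proposition 6(ii) when $r>2$. Together with Proposition 3, this gives
$$\varepsilon:=\mathbb P\big(r'\ne\max\{r-2,0\}\big)=O(1/p).$$
By exchangeability,
$$\mathbb P(r\ge1)\le\mathbb P(r'<r)+\varepsilon=\mathbb P(r'>r)+\varepsilon\le2\varepsilon=O(n^{-c}).$$

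For $\lambda\ne d$, this proves the theorem when $d\le n/2$, because a singular integer matrix is singular modulo $p$. For $\lambda=d$, it shows that $G_{n,d}$ is disconnected with probability $O(n^{-c})$, because a disconnected graph has a singular reduced Laplacian.

Now let $n/2<d\le n-4$. The complement is a uniformly random $\bar d$-regular graph, where $3\le\bar d=n-1-d\le n/2$. An eigenvector of $A$ with eigenvalue $\lambda\ne d$ is orthogonal to $\mathbf 1$. It is therefore an eigenvector of $\bar A$ with eigenvalue $-1-\lambda$.

If $-1-\lambda\ne\bar d$, we apply the case already proved. If $-1-\lambda=\bar d$, such an eigenvector exists only when the complement is disconnected. In both cases the probability is $O(n^{-c})$. ∎

### Proof of Theorem 2

Take any sequence of permitted parameters $(n,d,\lambda)$ with $n\to\infty$, where $\lambda=d$ for the sandpile group. Fix a power $q>1$ of $p$ with $(q/p)P=0$. A finitely generated $\mathbb Z_p$-module is isomorphic to $P$ exactly when its reduction modulo $q$ is. So it suffices to show that
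$$\mathbb P(\operatorname{coker}M(G)\cong P)\to w_p(P).$$
Let $\pi_n$ be the common law of $[M(G)]$ and $[M(G')]$.

*Tightness.* Fix $r_0\ge2$. By Propositions 3 and 6(ii),
$$\varepsilon_0:=\mathbb P(r\ge r_0,\ r'\ne r-2)\le2p^{1-r_0}+o(1).$$
By exchangeability,
$$\mathbb P(r\ge r_0+2)\le\mathbb P(r'\ge r_0,\ r=r'+2)+\varepsilon_0=\mathbb P(r\ge r_0,\ r'=r+2)+\varepsilon_0\le2\varepsilon_0.$$
There are finitely many classes of each corank, so the laws $\pi_n$ are tight.

*The limit.* By Propositions 3 and 6(i), for every fixed $r_0$,
$$\|\pi_n\Pi-\pi_n\|_{\mathrm{TV}}\le\mathbb P(r>r_0)+o(1).$$
By the tail bound just proved, the left side tends to zero. By tightness, every subsequence of $(\pi_n)$ has a further subsequence that converges in total variation to a probability law $\pi$. Any such limit satisfies $\pi\Pi=\pi$.

The chain $\Pi$ is irreducible and aperiodic on a countable state space. The convergence theorem for Markov chains therefore gives $\pi=\lim_{k\to\infty}\Pi^k([\varnothing],\cdot)$. This is the limiting law of the class of a uniformly random symmetric matrix of even size over $\mathbb Z/q$. By (F3), it gives mass $w_p(P)$ to the classes with cokernel $P$.

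The sequence of parameters was arbitrary, so the convergence is uniform. ∎

## References

1. E. Aigner-Horev and Y. Person, *On sparse random combinatorial matrices*, arXiv preprint, October 2020.
2. Á. Backhausz and B. Szegedy, *On large-girth regular graphs and random processes on trees*, Random Structures Algorithms 53 (2018).
3. P. Bourgade and J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.
4. J. Clancy, N. Kaplan, T. Leake, S. Payne and M. M. Wood, *On a Cohen–Lenstra heuristic for Jacobians of random graphs*, J. Algebraic Combin. 42 (2015).
5. K. Costello, T. Tao and V. Vu, *Random symmetric matrices are almost surely nonsingular*, Duke Math. J. 135 (2006).
6. A. Ferber, *Singularity of random symmetric matrices – simple proof*, arXiv:2006.07439.
7. A. Frieze, *Random structures and algorithms*, Proceedings of the ICM, 2014.
8. Y. He and J. Huang, *The oriented Kesten–McKay law for random regular digraphs*, arXiv:2609.05297.
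9. Y. He, J. Huang and X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.
10. J. Huang, *Invertibility of adjacency matrices for random d-regular graphs*, Duke Math. J. 170 (2021).
11. B. Landon, P. Sosoe and H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019).
12. A. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann and P. Youssef, *The rank of random regular digraphs of constant degree*, arXiv:1801.05577.
13. B. McKay and N. Wormald, *Asymptotic enumeration by degree sequence of graphs with degrees $o(n^{1/2})$*, Combinatorica 11 (1991).
14. A. Mészáros, *The distribution of sandpile groups of random regular graphs*, Trans. Amer. Math. Soc. 373 (2020).
15. H. Nguyen and M. M. Wood, *Cokernels of adjacency matrices of random r-regular graphs*, arXiv preprint, 2018.
16. OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint, github.com/openai/math, September 2026.
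17. Z. Song, H. Wang, S. Yin and K. Yu, *The singularity probability of dense random regular graphs*, arXiv:2610.09380.
18. K. Tikhomirov and P. Youssef, *The spectral gap of dense random regular graphs*, Ann. Probab. 47 (2019).
19. V. Vu, *Random discrete matrices*, in Horizons of Combinatorics, Springer, 2008.
20. V. Vu, *Recent progress in combinatorial random matrix theory*, arXiv:2005.02797.
21. M. M. Wood, *The distribution of sandpile groups of random graphs*, J. Amer. Math. Soc. 30 (2017).
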